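\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\SU}{\mathrm{SU}}\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\CO}{\mathcal{CO}}\newcommand{\A}{\mathcal{A}}\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\RHom}{\operatorname{RHom}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}
\title{Floer cohomology of homogeneous Lagrangians and the loop group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
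We determine when a Lagrangian orbit of a compact semisimple group $K$ in a monotone symplectic manifold has non-zero self-Floer cohomology with some irreducible local system. The answer depends only on the action of $H_*(\Omega K)$ on quantum cohomology, and is valid in every characteristic and for stabilisers of any dimension. In projective space it becomes the vanishing of certain Chern classes modulo $p$, which we evaluate for all orbits of simple groups. A key step is to show that a heavy Lagrangian of positive Ricci curvature is Floer-theoretically non-trivial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The Floer theory of a Lagrangian orbit of a compact group $K$ depends strikingly on the coefficient field. Evans and Lekili \cite{EL1} discovered that the Chiang Lagrangian, an $\SU(2)$-orbit in $\C\PP^3$, has non-zero self-Floer cohomology only in characteristic $5$. Smith \cite{Sm1} found characteristic $2$ for its three Platonic relatives. Konstantinov \cite{Ko} then showed that the Chiang Lagrangian is non-trivial in characteristic $2$ as well, if one uses a local system of rank two. Other families have been treated one at a time \cite{Ir,Sm2}. The goal set in \cite{Sm1} was a general theory of homogeneous Lagrangians, and the origin of the primes was left unexplained there.

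The closest earlier result is due to Evans and Lekili \cite{EL2}. For a free orbit $L$, and a characteristic in which $K$ has no torsion, they express $L\times L$ as a Koszul complex built from the diagonal. They deduce that $L$ split-generates any summand of the Fukaya category in which it is non-zero. This fits Teleman's proposal \cite{Te} that symplectic reduction is governed by an action of the loop group $\Omega K$ on quantum cohomology, whose closed-string version was proved for free actions by Pomerleano--Teleman \cite{PT}; see also \cite{Ch}. However, many homogeneous Lagrangians have stabilisers of positive dimension. Zero is then a critical value of the moment map, and the composition of correspondences behind \cite{EL2} is not transverse. Moreover the interesting primes are often torsion primes of $K$.

In this paper we give a criterion for non-vanishing which has neither restriction and involves no counting of discs.

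\subsection{Outline of the paper}

Throughout, $X$ is a closed, simply connected, monotone symplectic manifold and $k$ is an algebraically closed field. A Lagrangian is \emph{admissible} if it is closed, connected and oriented, has finite fundamental group, and is spin unless $\operatorname{char}k=2$. Section~\ref{secPrel} fixes conventions and recalls Entov and Polterovich's notion of a \emph{heavy} set. Heavy sets are non-displaceable, and Lagrangians with non-zero Floer cohomology are heavy. In Section~\ref{secHeavy} we prove a converse to the latter fact.

\begin{mthm}[Lemma~\ref{lemAlb}, Proposition~\ref{propHeavy}]\label{thm1}
Let $L\subset X$ be an admissible Lagrangian which admits a metric of positive Ricci curvature. Then $L$ is heavy over $k$ if and only if $HF^*((L,E),(L,E))\neq0$ for some irreducible $k$-local system $E$.
\end{mthm}

We compare the Floer complex of a Hamiltonian having a deep well along $L$ with the Hochschild complex of $L$. Both are deformations of complexes computing the homology of the free loop space of $L$. The idea of viewing quantum cohomology as such a deformation, and the positivity argument we use, come from \cite{BSV}. A closed-string characterisation of heaviness was given in \cite{MSV}.

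In Section~\ref{secLevel} we let a compact simply connected group $K$ act on $X$ with moment map $\mu$. Savelyev \cite{Sa}, extending Seidel's representation, defined a ring homomorphism $S\colon H_*(\Omega K;k)\to QH^{-*}(X)$. Let $I_K\subset QH^*(X)$ be the ideal generated by the images of the classes of positive degree.

\begin{mthm}[Propositions~\ref{propNec} and \ref{propSuff}]\label{thm2}
The set $\mu^{-1}(0)$ is heavy over $k$ if and only if $I_K\neq QH^*(X)$.
\end{mthm}

Nothing is assumed here about the action on $\mu^{-1}(0)$, which may be singular. The proof treats the group as a Lagrange multiplier, as Givental \cite{Gi} did for tori, and uses a Koszul complex in the spirit of \cite{EL2}. Together the two theorems give our main result.

\begin{mthm}[Corollary~\ref{corMain}]\label{thm3}
For an admissible Lagrangian $K$-orbit $L\subset X$ the following are equivalent:
\begin{enumerate}
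\item[(i)] $L$ has non-zero self-Floer cohomology with some irreducible $k$-local system.
\item[(ii)] $L$ is heavy over $k$.
\item[(iii)] $I_K\neq QH^*(X)$.
\end{enumerate}
\end{mthm}

Section~\ref{secProj} makes this explicit in projective space. A unitary representation $V$ of $K$ defines a virtual bundle on $\Omega K$ by Bott periodicity. Let $b(V)$ be its total Chern class.

\begin{mthm}[Corollary~\ref{corProj}, Proposition~\ref{propTable}]\label{thm4}
The set $\mu^{-1}(0)\subset\PP(V)$ is heavy over $k$ if and only if $b(V)=1$ in $H^*(\Omega K;k)$. For the Lagrangian orbits of simple groups, the characteristics in which this holds are given in Table~\ref{tab}.
\end{mthm}

For the Chiang Lagrangian the condition is that the characteristic divides the Dynkin index of $S^3\C^2$, which is $10$. This accounts for both known primes and excludes all others. The table also contains orbits of $\SU(6)$, $\Spin(10)$, $\Spin(12)$, $\Spin(14)$, $E_6$ and $E_7$ whose non-displaceability appears to be new. As a further application we settle the cases left open by Iriyeh--Ma--Miyaoka--Ohnita \cite{IMMO}, so that the Gauss image of every isoparametric hypersurface in a sphere is non-displaceable (Corollary~\ref{corGauss}).

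Theorem~\ref{thm3} decides whether Floer cohomology vanishes. It does not give its rank or identify the local system, and it does not cover orbits with infinite fundamental group. When the criterion fails we make no claim that $L$ is displaceable.

\section{Preliminaries}\label{secPrel}

\subsection{Heavy sets}

Let $\dim X=2n$ and scale $\omega$ so that $[\omega]=c_1(X)$. We work over $\Lambda=k[q^{\pm1}]$, with $q$ of degree $2$, so all Floer complexes are $\Z$-graded and finite-dimensional in each degree. A capped orbit $(x,w)$ of $H$ has action $\A=\int H\,dt-\int w^*\omega$. The differential increases action, and $q$ raises it by $1$.

For a homogeneous class $a\in QH^*(X)$, let $\sigma(a,H)$ be the supremum of those $c$ for which $a$ has a representative in $CF^*(H)$ of action at least $c$. This spectral invariant is continuous and monotone in $H$, and
\begin{equation}\label{eqTri}
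\sigma(a+b,H)\geq\min\{\sigma(a,H),\sigma(b,H)\},\quad
\sigma(a*b,H\#G)\geq\sigma(a,H)+\sigma(b,G).
\end{equation}
For degree reasons $\sigma(b,0)\geq D-n$ if $b$ has degree at least $2D$.

\begin{defn}
A closed set $Z\subset X$ is \emph{heavy} if $\sigma(1,H)\leq\max_ZH$ for every autonomous $H$.
\end{defn}

By \eqref{eqTri} it is equivalent to impose the same bound on $\bar\sigma(H)=\lim_j\sigma(1,jH)/j$. So this is heaviness with respect to the unit in the sense of \cite{EP}, in cohomological conventions. Heavy sets are non-empty and non-displaceable \cite{EP}.

\subsection{Lagrangians}

Let $L$ be admissible. Since $H^1(L;\R)=0$, the area of a class in $H_2(X,L)$ is half its Maslov index. We denote this integer by $m$. We use the classical monotone Fukaya category and closed--open map \cite{Sh,RS}, with local systems of finite rank \cite{Ko}. The count of index $2$ discs is a parallel endomorphism of a local system $E$, so for irreducible $E$ it is a scalar $w(E)$. On $CF^*((L,E),(L,E'))$ we have $d^2=\pm(w(E)-w(E'))q$, and otherwise the $A_\infty$ relations hold.

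\begin{lem}[\cite{Al,BC,EP}]\label{lemAlb}
If $HF^*((L,E),(L,E))\neq0$ then $L$ is heavy.
\end{lem}
\begin{proof}
The closed--open map from $CF^*(H)$ to $CF^*((L,E),(L,E))$ preserves units and lowers action by at most $\max_LH$ plus a constant. The unit of the target is non-zero, so its representatives have bounded action. Hence $\sigma(1,H)-\max_LH$ is bounded above, and $\bar\sigma(H)\leq\max_LH$.
\end{proof}

\subsection{The loop group}\label{sscLoop}

Let $K$ be compact and simply connected. By Bott \cite{Bo}, $H_*(\Omega K;\Z)$ is a finitely generated commutative ring which is torsion-free and concentrated in even degrees. It has a basis represented by closed oriented manifolds $B\to\Omega K$.

Such a family gives a bundle over $B\times\C\PP^1$ with fibre $X$, by clutching. The class $S([B])$ counts pairs consisting of $b\in B$ and a holomorphic section over $\{b\}\times\C\PP^1$, evaluated at $\infty$ \cite{Sa}. Equivalently, $S([B])*$ is the continuation map on Floer cohomology parametrised by this family of loops.

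A path $\gamma$ in $K$ starting at $1$ acts by the flow of $F_\gamma=\langle\mu,\dot\gamma\gamma^{-1}\rangle$. If $\gamma$ is a loop then $x(t)\mapsto\gamma(t)x(t)$ identifies $CF^*(H)$ with $CF^*(F_\gamma\#H)$. This preserves degree and action, because $\gamma$ is contractible and $\mu$ has mean zero.

\section{Heavy Lagrangians}\label{secHeavy}

In this section $L$ is admissible and carries a metric of positive Ricci curvature.

\subsection{The cotangent bundle}

Let $\F_0$ be the $\Z$-graded Fukaya category of $T^*L$ over $k$ whose objects are the zero section with its irreducible local systems.

\begin{prop}\label{propLocal}
The closed--open map $SH^*(T^*L)\to HH^*(\F_0)$ is an isomorphism.
\end{prop}
\begin{proof}
Abouzaid \cite{Ab} proved that the unit of $SH^*(T^*L)$ lies in the image of the open--closed map, and that the wrapped category is generated by a fibre, with endomorphism algebra $A=C_{-*}(\Omega L)$. The object $(L,E)$ corresponds to the module $E$ over $H^0(A)=k[\pi_1L]$. By \cite[Theorem 1.1]{Ga}, the closed--open map $SH^*(T^*L)\to HH^*(A)$ is therefore an isomorphism. It remains to show that restriction to $\F_0$ is an isomorphism. This is a form of Koszul duality, and we follow Keller's argument \cite{Ke}.

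Let $R$ be the sum of the irreducible modules, and put $B=\RHom_A(R,R)$ and $\hat A=\RHom_B(R,R)$. Then $HH^*(\F_0)=HH^*(B)$ and $HH^*(A,\hat A)$ are both the endomorphisms of $R$ as a bimodule, and restriction is induced by $A\to\hat A$. So it suffices to prove that this map is a quasi-isomorphism.

For an $A$-module $N$ consider the natural map
\[
N\to\RHom_B(\RHom_A(N,R),R).
\]
It is a quasi-isomorphism for summands of $R$, and hence whenever $H^*(N)$ is finite-dimensional. This applies to $\tau_{\geq-j}A$, since $\pi_1L$ is finite. For $N=\tau_{<-j}A$, the module $\RHom_A(N,R)$ lies in degrees greater than $j$. As $H^{<0}(B)=0$ and $H^0(B)$ is semisimple, this module has a semifree resolution with generators in degrees greater than $j$. Its dual thus lies in degrees less than $-j$. Letting $j\to\infty$ finishes the proof.
\end{proof}

\subsection{The Hamiltonian}\label{sscHam}

Let $\theta$ be the Liouville form on $T^*L$ and $r$ the length of a covector. By the Bonnet--Myers argument, the index of a closed geodesic of length $\ell$ grows at least linearly with $\ell$. So there are constants $c,C>0$ such that any Hamiltonian orbit arising from this geodesic has degree at most $C-c\ell$ in the grading of $T^*L$. Choose $\eps<c/2$ so that $U=\{r\leq\eps\}$ is a Weinstein neighbourhood of $L$ in $X$.

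Take a large $\lambda$ which is not the length of a closed geodesic. Let $H$ be constant outside $U$ and an increasing function $h(r)$ inside, where $h$ is convex for $r\le1/(8\lambda)$ with $h(0)>0$, equals $\lambda r$ from there to $\eps/2$, and is concave on $[\eps/2,\eps]$. Then $H|_L\leq1/8$. Call $\{\eps/4\leq r\leq\eps/2\}$ the \emph{neck}. Perturb $H$ slightly away from the neck to make it non-degenerate. Its orbits are then \emph{inner} or \emph{outer}, according to which side of the neck they lie on.

An orbit $x$ in $U$ has a canonical generator $q^{m(w)}(x,w)$, where $w$ is any cap and we use $H_2(X,U)=H_2(X,L)$. Its degree and action are those computed in $T^*L$. In particular inner orbits have action in $(-1/4,1/4)$. They span the Floer complex $C_0$ of a Hamiltonian of slope $\lambda$ on $T^*L$.

\begin{lem}\label{lemSlope}
For sufficiently large $\lambda$:
\begin{enumerate}
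\item[(i)] $H^j(C_0)\to SH^j(T^*L)$ is an isomorphism for all $j\geq-1$.
\item[(ii)] Every outer generator of $CF^*(H)$ of degree at least $-1$ has action at least $1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Increasing the slope only adds generators of degree at most $C-c\lambda$.

(ii) Let $x$ be an outer orbit over a geodesic of length $\ell$. If $q^jx$ has degree at least $-1$ then $j\geq(c\ell-C-1)/2$. Up to a small error its action is therefore at least
\[
\lambda\eps/2-\eps\ell+(c\ell-C-1)/2\geq\lambda\eps/2-(C+1)/2.
\]
The constant orbits outside $U$ have degree at most $2n$ and action at least $\lambda\eps/2$, so they satisfy a similar bound.
\end{proof}

\subsection{Positivity}

We need three kinds of curve: Floer cylinders for $H$, polygons with boundary on $L$, and polygons with one interior input asymptotic to an orbit of $H$. We take all almost complex structures to be of contact type on the neck. The Hamiltonian perturbations used to define the Floer complexes of $L$ are supported in $\{r<\eps/4\}$. Outside this region we take the Hamiltonian term on a domain $\Sigma$ to be $H_\phi\,d\phi$, where $\phi\colon\Sigma\to\R/\Z$ is the angular coordinate on cylindrical ends and is constant on strip-like ends. If there is no cylindrical end then $\phi$ is constant. The curvature thus vanishes on the neck and beyond. No curve is contained in the neck, so transversality can be achieved within this class of data.

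A curve $u$ whose asymptotics are all inner defines a class in $H_2(X,U)$, and it is counted with weight $q^{m(u)}$. If the input is a capped outer orbit, we define $m(u)$ by gluing on the cap.

\begin{lem}\label{lemPos}
\begin{enumerate}
\item[(i)] If all asymptotics of $u$ are inner then $m(u)\geq0$, with equality only if $u$ does not cross the neck.
\item[(ii)] If the interior input is a capped outer orbit $y$ and the other asymptotics are inner, then $m(u)\geq\A(y)$.
\end{enumerate}
\end{lem}
\begin{proof}
This is the integrated maximum principle \cite[Lemma 7.2]{AS}, used as in \cite{BSV}. Choose a regular value $r_0$ of $r\circ u$ in the neck, and let $\Sigma'$ be the part of $\Sigma$ mapping outside $\{r<r_0\}$. It is disjoint from $\partial\Sigma$. By Stokes' theorem the energy of $u|_{\Sigma'}$ is
\[
m(u)-\A(y)+\int_{\partial\Sigma'}(u^*\theta-H\,d\phi),
\]
where the term $\A(y)$ is absent in case (i). On the neck $H=\theta(X_H)$ and $dr\circ J=-\theta$. So by Floer's equation, the integrand evaluated on a positive tangent vector to $\partial\Sigma'$ is the derivative of $r\circ u$ along the outward normal. This is non-positive, and both inequalities follow.

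If $m(u)=0$ in case (i) then $du=X_H\,d\phi$ on $\Sigma'$. Since $X_H$ preserves $r$ on the neck and $r_0$ is a regular value, $\Sigma'$ must be empty.
\end{proof}

\subsection{The closed--open map}

For $w\in k$ let $\F_w$ be the $A_\infty$ category whose objects are the $(L,E)$ with $E$ irreducible and $w(E)=w$. By Lemma~\ref{lemPos} it is defined over $k[q]$, and its reduction modulo $q$ is a full subcategory of $\F_0$. (We use the subscript $w$ only for these deformed categories.) Let
\[
P=\prod_wCC^*(\F_w)
\]
be the product of their Hochschild cochain complexes over $k[q]$.

\begin{lem}\label{lemSplit}
Restriction gives an isomorphism $HH^*(\F_0)\cong H^*(P/qP)$.
\end{lem}
\begin{proof}
Suppose $w(E)\neq w(E')$ and write $d=d_0+qd_1+\cdots$ on $CF^*((L,E),(L,E'))$. Then $d_0d_1+d_1d_0$ is a non-zero scalar, so $d_0$ is acyclic. Objects with different values of $w$ are thus orthogonal in $\F_0$.
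\end{proof}

\begin{lem}\label{lemAcyc}
If $HF^*((L,E),(L,E))=0$ for every irreducible $E$, then $P[q^{-1}]$ is acyclic.
\end{lem}
\begin{proof}
Every object of $\F_w\otimes\Lambda$ is zero, so its morphism complexes are acyclic. The length filtration is complete, so $CC^*(\F_w\otimes\Lambda)$ is acyclic too. We must compare this with $CC^*(\F_w)[q^{-1}]$, where the powers of $q^{-1}$ have to be bounded independently of the length.

Introduce homotopy units as in \cite[Section 4]{Sh} and apply homological perturbation. This replaces $\F_w$ by a quasi-isomorphic, strictly unital structure on the modules $H^*(L;\Hom(E,E'))[q]$. We may then use normalised cochains. By Schur's lemma the degree $0$ parts of these modules are spanned by the units, so the inputs of a normalised cochain have degree at least $1$. The output lies in $H^{\leq n}(L;\Hom(E,E'))[q]$. Hence the coefficient of each power of $q$ in such a cochain has degree at most $n$, whatever its length. A cochain of total degree $e$ over $\Lambda$ therefore involves only powers $q^j$ with $2j\geq e-n$, and the two complexes coincide.
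\end{proof}

\begin{prop}\label{propHeavy}
If $HF^*((L,E),(L,E))=0$ for every irreducible $E$, then $L$ is not heavy.
\end{prop}
\begin{proof}
Take $H$ as above and consider the chain map $\CO\colon CF^*(H)\to P[q^{-1}]$. By Lemma~\ref{lemPos} it sends generators of action at least $1/2$ into $qP$. It therefore descends to a map
\[
Q\coloneq CF^*(H)/CF^*_{\geq1/2}(H)\longrightarrow Q'\coloneq P[q^{-1}]/qP.
\]
By Lemma~\ref{lemSlope}(ii), in degrees at least $-1$ the complex $Q$ is spanned by the $q^jx$ with $x$ inner and $j\leq0$. By Lemma~\ref{lemPos}(i), the differentials and $\CO$ do not decrease $j$. The parts which preserve $j$ are the differentials of $C_0$ and $P/qP$, and the closed--open map $\CO_0\colon C_0\to P/qP$ of $T^*L$. By Proposition~\ref{propLocal} and Lemmas~\ref{lemSlope}(i) and \ref{lemSplit}, $\CO_0$ is an isomorphism on cohomology in degrees at least $-1$.

We claim that $H^0(Q)\to H^0(Q')$ is injective. Let $z\in Q^0$ be a cocycle with $\CO(z)=\delta\eta$, and let $q^j$ be the lowest power occurring in $z$ or $\eta$. Its coefficients $z_j$ and $\eta_j$ have degrees $-2j\geq0$ and $-2j-1\geq-1$, and satisfy $d_0z_j=0$ and $\CO_0(z_j)=\delta_0\eta_j$. So there are $x$ and $\xi$ with
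\[
z_j=d_0x,\qquad\eta_j=\CO_0(x)+\delta_0\xi.
\]
Replace $z$ by $z-d(q^jx)$ and $\eta$ by $\eta-\CO(q^jx)-\delta(q^j\xi)$. This preserves the relation and increases $j$. After finitely many steps $z=0$, which proves the claim.

By Lemma~\ref{lemAcyc}, the image under $\CO$ of a cocycle representing $1$ is exact. The claim then shows that $1$ vanishes in $H^0(Q)$, so $\sigma(1,H)\geq1/2$. Letting the perturbation of $H$ tend to zero, the same holds for the autonomous Hamiltonian, which is at most $1/8$ on $L$.
\end{proof}

\section{The zero level of the moment map}\label{secLevel}

Now let $K$ be compact and simply connected, and let $Z=\mu^{-1}(0)$. Fix an invariant norm on the Lie algebra.

\subsection{The obstruction}

\begin{prop}\label{propNec}
If $I_K=QH^*(X)$ then $Z$ is not heavy.
\end{prop}
\begin{proof}
Every power of $I_K$ contains $1$, and $S$ is a ring homomorphism. So we can write $1=\sum_ib_i*S(a_i)$, where each $a_i$, and hence each $b_i$, has degree at least $2n+4$. Represent the $a_i$ by compact families of smooth loops $\gamma$. There is a constant $C$ with $|F_\gamma|\leq C|\mu|$ for all of them.

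Put $H=(1+C^2|\mu|^2)^{1/2}$. This is $K$-invariant, so $F_\gamma\#H=F_\gamma+H>0$. The class $S(a_i)$ is represented in $CF^*(H)$ by counting PSS planes for the Hamiltonians $F_\gamma\#H$, as $\gamma$ varies in its family, and applying the identification of Section~\ref{sscLoop}. Since these Hamiltonians are positive, the output has non-negative action. Thus $\sigma(S(a_i),H)\geq0$, and \eqref{eqTri} gives $\sigma(1,H)\geq2$. But $H=1$ on $Z$.
\end{proof}

\subsection{Floer cohomology over the group}

Consider pairs $(g,x)$, where $g\in K$ and $x\colon[0,1]\to X$ satisfies $gx(1)=x(0)$. A path $\gamma$ from $1$ to $g$ turns $x$ into the loop $\gamma(t)x(t)$. We define the cappings, grading and action $\A_H(g,x)$ of the pair to be those of this loop for $F_\gamma\#H$. By Section~\ref{sscLoop} they are independent of $\gamma$.

Over a contractible open subset of $K$ we can choose $\gamma$ smoothly in $g$, and $\A_H$ is then a parametrised action functional in the sense of Bourgeois--Oancea \cite{BO1}. Differentiating in $x$ and in $g$ shows that $(g,x)$ is critical if and only if $x$ is a trajectory of $H$ and $\mu(x(0))=0$.

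Choose a metric on $K$ and a Hamiltonian connection on the fibration over $K\times S^1$ with monodromy $g$. The gradient equation is then Floer's equation coupled to an ordinary differential equation for $g$. Since $K$ is closed and $X$ is monotone, the construction of \cite{BO1} applies. After a small perturbation it gives a Floer complex filtered by action, whose cohomology $Y$ is independent of $H$.

A non-zero homogeneous $y\in Y$ therefore has a spectral invariant $\tau(y,H)$. As in the unparametrised theory, this is a critical value of $\A_H$ and depends continuously on $H$. Adding a puncture to the cylinder makes $Y$ a unital module over $HF^*(H)$, and the energy identity gives
\begin{equation}\label{eqMod}
\tau(y,H)\geq\sigma(1,H)+\tau(y,0).
\end{equation}

\begin{lem}\label{lemY}
If $Y\neq0$ then $Z$ is heavy.
\end{lem}
\begin{proof}
Let $H_s=s|\mu|^2$, which vanishes to first order along $Z$. The critical points of $\A_{H_s}$ are the pairs $(g,x)$ with $x$ a constant path in $Z$ fixed by $g$, and their actions are independent of $s$.

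These actions are rational. Indeed, modulo $\Z$ the action is additive in $g$. Some power of $g$ lies in the identity component of the stabiliser of $x$, and for this power we can take $\gamma$ inside the stabiliser, which gives integer action.

So for $y\neq0$ the continuous function $s\mapsto\tau(y,H_s)$ is constant, and \eqref{eqMod} gives $\sigma(1,H_s)\leq0$. By compactness, any $H$ which is negative on $Z$ satisfies $H\leq H_s$ for large $s$. Hence $\sigma(1,H)\leq0$ for all such $H$, which is equivalent to heaviness.
\end{proof}

To compute $Y$ we forget the filtration. Let $A=C_{-*}(\Omega K;k)$. The continuation maps parametrised by chains of loops make the Floer complex of $X$ into a right $A_\infty$-module $M$ over $A$. Its cohomology is $QH^*(X)$, on which $a\in H_*(\Omega K)$ acts as $S(a)*$.

\begin{lem}\label{lemMorse}
Up to a shift, $Y\cong H^*(M\otimes^{\mathbb L}_Ak)$.
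\end{lem}
\begin{proof}
We use the comparison made in \cite{BO2}. Pick a Morse function $f$ on $K$. Homotope the Hamiltonians and the connection to be independent of $g$ near its critical points, and add a large multiple of $f$ to the functional. The $g$-component of each gradient line is then a trajectory of a pseudo-gradient for $f$, of uniformly bounded length. Now scale to zero the term coupling the equation for $g$ to the loop. The length bound gives a uniform energy bound throughout, so the cohomology does not change.

The result is Hutchings' complex of the family \cite{Hu}. It is generated by the Floer complexes over the critical points of $f$, and its differential consists of the continuation maps parametrised by the spaces of trajectories of $f$. In other words it is the Morse complex of $K$ with differential graded coefficients in $M$. By \cite{BDHO} this computes $M\otimes^{\mathbb L}_Ak$.
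\end{proof}

\subsection{The Koszul complex}

\begin{prop}\label{propSuff}
If $I_K\neq QH^*(X)$ then $Z$ is heavy.
\end{prop}
\begin{proof}
By Lemmas~\ref{lemY} and \ref{lemMorse} it suffices to show that $M\otimes^{\mathbb L}_Ak\neq0$. Choose homogeneous generators $a_1,\dots,a_l$ of positive degree for the algebra $H_*(\Omega K;k)$. Since $\Omega K$ is a double loop space, multiplication by $a_i$ is represented by a bimodule endomorphism of $A$. Let $A/a_i$ be its cone, and put
\[
\kappa=A/a_1\otimes^{\mathbb L}_A\cdots\otimes^{\mathbb L}_AA/a_l.
\]
By the long exact sequences of the cones, $H^*(\kappa)$ is a finitely generated module on which each $a_i$ is nilpotent. It is therefore finite-dimensional. Since $A$ lies in non-positive degrees and $H^0(A)=k$, the Postnikov filtration expresses $\kappa$, as a left module, as a finite iterated extension of shifts of $k$. So it suffices to show that $M\otimes^{\mathbb L}_A\kappa\neq0$.

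For a graded $\Lambda[a_1,\dots,a_l]$-module $N$ of finite rank over $\Lambda$, let $N_0$ be the summand on which all the $a_i$ are nilpotent. The functor $N\mapsto N_0$ is exact, and our hypothesis says that $H^*(M)_0\neq0$. We obtain $M\otimes^{\mathbb L}_A\kappa$ from $M$ by taking the cones of $a_1,\dots,a_l$ in turn. A nilpotent operator on a non-zero module is not invertible, so the summand $H^*(\,\cdot\,)_0$ remains non-zero at each step.
\end{proof}

\begin{cor}\label{corMain}
Theorem~\ref{thm3} holds.
\end{cor}
\begin{proof}
Since $L$ is isotropic, $\mu|_L$ annihilates all commutators, so $L\subset Z$. In an equivariant Weinstein neighbourhood $\mu$ is the moment map of the cotangent action, which vanishes only on the zero section. Thus $L$ is open in $Z$. But $Z$ is connected \cite{Ki}, so $L=Z$, and Theorem~\ref{thm2} gives (ii)$\iff$(iii). A compact homogeneous space with finite fundamental group has a metric of positive Ricci curvature \cite{Na}, so Theorem~\ref{thm1} gives (i)$\iff$(ii).
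\end{proof}

\section{Projective space and other examples}\label{secProj}

\subsection{The Seidel map}

Let $V$ be a unitary representation of $K$ of dimension $N\geq2$. Clutching gives a vector bundle $\mathcal V$ over $\Omega K\times\C\PP^1$. Let $\mathcal E$ be the index bundle of $\bar\partial$ on $\mathcal V(-1)$, which has rank $0$. We define
\[
b(V)=c(\mathcal E)=1+b_1+b_2+\cdots\in H^*(\Omega K;\Z).
\]
Note that $b(V\oplus V')=b(V)b(V')$. Recall that $QH^*(\PP(V))=\Lambda[h]/(h^N-q^N)$, so the hyperplane class $h$ is invertible.

\begin{prop}\label{propSegre}
For $a\in H_{2d}(\Omega K)$ we have $S(a)=\langle b(V)^{-1},a\rangle\,h^{-d}$.
\end{prop}
\begin{proof}
Represent $a$ by a manifold $B$ and choose a generic family of $\bar\partial$-operators on $\mathcal V$ over $B$. Holomorphic sections of $\PP(\mathcal V)$ of vertical Chern number $jN$ correspond to nowhere-vanishing holomorphic sections $s$ of $\mathcal V(j)$, up to scale.

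The space $\mathcal M_j$ of all pairs $(b,[s])$ with $s\neq0$ holomorphic is a closed oriented manifold of dimension $2i$, where $i=d+(j+1)N-1$. For degree reasons, only the $j$ with $0\leq i\leq N-1$ contributes. Its contribution is $q^{jN}h^{N-1-i}=h^{-d}$ times the number of sections for which $i$ generic linear forms vanish on $s(\infty)$.

Sections with a zero have codimension $2N-2$ in $\mathcal M_j$, and those vanishing at $\infty$ have codimension $2N>2i$, so neither is counted. There is no bubbling because $\mathcal M_{j'}$ is empty for $j'<j$. The number is therefore $\int_{\mathcal M_j}c_1(\mathcal O(1))^i$, which is the Segre number of the index bundle of $\mathcal V(j)$ over $B$. This bundle differs from $\mathcal E$ by a trivial one, so we obtain $\langle c(\mathcal E)^{-1},a\rangle$.
\end{proof}

\begin{cor}\label{corProj}
The set $\mu^{-1}(0)\subset\PP(V)$ is heavy over $k$ if and only if $b(V)=1$ in $H^*(\Omega K;k)$.\qed
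\end{cor}

\subsection{Computing the Chern classes}

Write $\log b(V)=\sum_j(-1)^{j-1}P_j/j$, where $P_j=j!\operatorname{ch}_j(\mathcal E)$. By the index theorem, $P_j$ is proportional to the double cohomology suspension of $\operatorname{ch}_{j+1}(V)\in H^*(BK;\Q)$. Suspension kills decomposables, so $P_j=0$ unless $j$ is an exponent of $K$. For simple $K$, the class $P_1=b_1$ is the Dynkin index of $V$ times a generator.

A coweight $\nu$ with centraliser $K_\nu$ gives a family of loops $g\nu g^{-1}\nu^{-1}$ parametrised by $K/K_\nu$. Splitting $V$ into weight spaces shows that, on this family,
\begin{equation}\label{eqP}
P_j=\sum_{\text{weights }\alpha}\langle\alpha,\nu\rangle\,\alpha^j\in H^{2j}(K/K_\nu).
\end{equation}
Here we ignore the sign convention for $\nu$, which does not affect divisibility.

\begin{lem}\label{lemTest}
Let $p$ be a prime.
\begin{enumerate}
\item[(i)] $b(V)\equiv1\bmod p$ if and only if every $P_j/j$ lies in $pH^*(\Omega K;\Z_{(p)})$.
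\item[(ii)] If $j$ is minimal with $b_j\not\equiv0\bmod p$, then $j$ is an exponent of $K$, and $j=up^e$ with $0<u<p$.
\end{enumerate}
\end{lem}
\begin{proof}
If $b_1,\dots,b_{j-1}$ are divisible by $p$ then $b_j\equiv\pm P_j/j\bmod p$, because $p^i/i\in p\Z_{(p)}$ for all $i\geq1$. This gives (i) and the first part of (ii).

For the second part, suppose $j=(vp+u)p^e$ with $v\geq1$ and $0<u<p$. Put $i=j-(p-1)p^e$. The Steenrod power $\mathcal P^{p^e}b_i$ equals $\pm\binom{i-1}{p^e}b_j$ modulo products of lower Chern classes \cite{BS}. By Lucas' theorem the coefficient is $\pm u$ modulo $p$, so $b_j\equiv0$.
\end{proof}

For $\SU(r)$ and $\nu=e_1$, the homology of $K/K_\nu=\C\PP^{r-1}$ generates that of $\Omega K$ \cite{Bo}. Pairing with $b(V)$ is multiplicative, so $b(V)\equiv1$ if and only if its pullback $f_V\in\Z[x]/(x^r)$ satisfies $f_V\equiv1$. From \eqref{eqP} we get $f_{\C^r}=1+x$, $f_{(\C^r)^*}=(1-x)^{-1}$, and
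\[
f_{S^2}=(1+x)^r(1+2x),\quad f_{\Lambda^2}=\frac{(1+x)^r}{1+2x},\quad
f_{\Lambda^3}=\frac{(1+x)^{\binom r2}(1+3x)}{(1+2x)^r}.
\]

\begin{ex}
Let $K=\prod_i\SU(r_i)$ act on $V=\bigotimes_i\C^{r_i}$. Then $\mu^{-1}(0)$ is the set of locally maximally entangled states. The $i$th factor gives $f_V=(1+x)^{N/r_i}$. So this set is heavy in characteristic $p$ if and only if, for every $i$, the largest power of $p$ dividing $N/r_i$ is at least $r_i$. For two factors of dimension $r$ we recover the condition that $r$ is a power of $p$ \cite{EL2,Sm2}. For three factors of dimension $6$ the condition holds with $p=3$.
\end{ex}

\subsection{Orbits of simple groups}

The Lagrangian orbits of simple groups in projective space were classified by Bedulli and Gori \cite{BG}. We omit those which are copies of $\R\PP^n$, where the relevant prime is well known to be $2$. We also omit the actions of $\SU(2r+1)$ and $\Spin(11)$ whose orbits coincide with those of $\SU(2r+2)$ and $\Spin(12)$. The rest appear in Table~\ref{tab}.

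\begin{table}[ht]
\centering
\begin{tabular}{llcl}\toprule
$K$ & $V$ & Dynkin index & Characteristics\\\midrule
$\SU(r)$ & $(\C^r)^{\oplus r}$ & $r$ & $p$, if $r$ is a power of $p$\\
$\SU(r)$ & $S^2\C^r$ & $r+2$ & $2$, if $r$ is a power of $2$\\
$\SU(2r)$, $r\geq2$ & $\Lambda^2\C^{2r}$ & $2r-2$ & $2$, if $r$ is a power of $2$\\
$\SU(2)$ & $S^3\C^2$ & $10$ & $2$ and $5$\\
$\SU(6)$ & $\Lambda^3\C^6$ & $6$ & $2$\\
$\SU(7)$ & $\Lambda^3\C^7$ & $10$ & none\\
$\SU(8)$ & $\Lambda^3\C^8$ & $15$ & none\\
$\mathrm{Sp}(3)$ & $\Lambda^3_0\C^6$ & $5$ & none\\
$\Spin(10)$ & $16\oplus16$ & $8$ & $2$\\
$\Spin(12)$ & $32$ & $8$ & $2$\\
$\Spin(14)$ & $64$ & $16$ & $2$\\
$E_6$ & $27$ & $6$ & $3$\\
$E_7$ & $56$ & $12$ & $2$\\\bottomrule
\end{tabular}
\medskip
\caption{The characteristics in which the Lagrangian orbit is heavy.}\label{tab}
\end{table}

\begin{prop}\label{propTable}
The Lagrangian orbit in $\PP(V)$ is heavy over $k$ exactly in the characteristics listed in Table~\ref{tab}.
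\end{prop}
\begin{proof}
The characteristic must divide the Dynkin index. We apply Lemma~\ref{lemTest} to the remaining primes.

\emph{Unitary groups.} We have $(1+x)^r\equiv1\bmod(p,x^r)$ exactly when $r$ is a power of $p$, which gives the first row. In the next two rows $P_1$ and $P_2$ have coefficients differing by $2$. This forces $p=2$, and then $f_V$ reduces to the same expression. (For $S^2\C^2$ the index is already a power of $2$.) For $S^3\C^2$ we have $f_V=1+10x$.

For $\Lambda^3\C^r$ with $r=6,7,8$, the coefficients of $(P_1,P_2/2,P_3/3)$ are
\[
(6,0,-2),\qquad(10,1,-8/3),\qquad(15,5/2,-3).
\]
Only $r=6$, $p=2$ survives, and then $f_V\equiv(1+x)^{16}\equiv1$.

\emph{The symplectic group.} Here $V=\Lambda^3\C^6-\C^6$, so $P_3(V)=-7P_3(\C^6)$. For $\nu=e_1$ this pulls back to $-14x^3$ on $\C\PP^5$, which excludes $p=5$.

\emph{Spin groups.} The only exponent of $\Spin(12)$ or $\Spin(14)$ which is a power of $2$ is $1$, and the indices are even. So $b(V)\equiv1\bmod2$. The half-spin representation of $\Spin(10)$ has even index, so its first odd Chern class is $b_j$ with $j\geq4$. Doubling the representation squares $b$, giving $j\geq8$, and $\Spin(10)$ has no such exponent.

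\emph{$E_6$.} The exponents are $1,4,5,7,8,11$. Only $1$ has the form $u3^e$ with $0<u<3$, so $b(V)\equiv1\bmod3$. On restriction to $\SU(6)$ we have $V=\Lambda^2\C^6\oplus2(\C^6)^*$, so $f_V\equiv1+x^4\bmod2$. This excludes $p=2$.

\emph{$E_7$.} The exponents are $1,5,7,9,11,13,17$, so $b(V)\equiv1\bmod2$. To exclude $p=3$, restrict to $\Spin(12)$, where $V$ is the sum of a half-spin representation and two vector representations. Take $\nu=e_1$, so that $K/K_\nu$ is the quadric $Q^{10}$, with hyperplane class $x$. For the half-spin representation, $\sum\langle\alpha,\nu\rangle e^\alpha$ is the derivative of the character in the direction $\nu$. Away from degree $10$ this is $16\tanh(x/2)$, which contributes $248x^9$ to $P_9$. The vector representations contribute $4x^9$. Hence $P_9/9=28x^9$, which is non-zero modulo $3$ since $x^9$ is twice a generator.
\end{proof}

By Lemma~\ref{lemAlb}, in all other characteristics the Floer cohomology vanishes for every irreducible local system, whenever it is defined. In the listed characteristics Theorem~\ref{thm3} shows that it is non-zero for some irreducible local system, with the exception of the second row. There the orbit is non-orientable, and non-vanishing is due to Iriyeh \cite{Ir}.

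To check admissibility in the other rows, note that the orbits in the first and fourth rows are parallelisable. In general the minimal Maslov number is $2N/\delta$, where $\delta$ is the degree of the fundamental invariant of $V$. We have $\delta=r$ for $\Lambda^2\C^{2r}$, $\delta=8$ for $\Spin(14)$, $\delta=3$ for $E_6$, and $\delta=4$ in the remaining cases. So the Maslov number is even and the orbit is orientable. Finally the $E_6$-orbit is spin, being a $\Z/3$-quotient of the $2$-connected space $E_6/F_4$.

\subsection{Gauss images}

An isoparametric hypersurface in $S^{n+1}$ has a Gauss image, which is a Lagrangian in the quadric $Q^n$. In \cite{IMMO} it is shown to be non-displaceable, except possibly when the number of principal curvatures and the multiplicities $(g,m_1,m_2)$ are $(3,1,1)$, $(4,1,l)$ or $(6,1,1)$. The first of these is the tetrahedral Lagrangian of \cite{Sm1}.

\begin{cor}\label{corGauss}
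The Gauss image of every isoparametric hypersurface in a sphere is non-displaceable.
\end{cor}
\begin{proof}
In the three remaining cases the hypersurface is homogeneous and the Gauss image is the zero level of the moment map; see \cite{IMMO} and the references there. Up to coverings, the groups are $\Spin(3)$ with $n=3$, $\mathrm{SO}(2)\times\Spin(l+2)$ with $n=2l+2$, and $\Spin(4)$ with $n=6$. Let $K$ be the spin factor and take $\operatorname{char}k=2$.

The ring $H_*(\Omega\Spin(r))$ is generated by the homology of $Q^{r-2}$ \cite{Bo}. So in each case $H_*(\Omega K)$ is generated by classes $a$ of degree $2j$ with $0<j<n/2$. For degree reasons, $S(a)$ is an integer multiple of $q^{-n}\ell_j$, where $\ell_j$ is the class of a linear subspace of dimension $j$.

Over $\Z$ we have $h^{n-j}=2\ell_j$ and $h^{n+1}=4q^nh$ \cite{Be}, and hence $\ell_j^2=q^nh^{n-2j}$. Thus $h$ and $\ell_j$ are nilpotent modulo $2$, so $I_K$ is proper. By Theorem~\ref{thm2}, $\mu_K^{-1}(0)$ is heavy. This settles the first and third cases.

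In the second case let $\mu'$ be the moment map of $\mathrm{SO}(2)$. By \cite[Theorem 1.11]{EP} one of its level sets is superheavy, meaning that $\bar\sigma(H)$ is at least the minimum of $H$ there. The action of $\mathrm O(2)$ reverses the sign of $\mu'$, and superheavy sets intersect, so this level is $0$. The functions $H=s|\mu_K|^2$ and $H'=s\mu'^2$ Poisson commute, so \eqref{eqTri} gives
\[
\bar\sigma(H+H')\leq\bar\sigma(H)-\bar\sigma(-H')\leq0
\]
for all $s\geq0$. As in Lemma~\ref{lemY}, the common zero set is heavy.
\end{proof}

\end{document}
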